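\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\D{{\mathbb D}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\B{{\mathbb B}}
\def\O{{\mathcal O}}
\def\DD{{\mathcal D}}
\def\LL{{\mathcal L}}

\begin{document}
\title{The Wahl singularities of stable Godeaux surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Wahl singularities which occur on stable limits of simply connected surfaces of general type with $p_g=0$ and $K^2=1$. There are exactly $44$, the largest index is $31$, and each of them defines a divisor in the Koll\'ar--Shepherd-Barron--Alexeev boundary. No assumption is made on the other singularities of the limit. We also identify the surfaces in these divisors: they are rational as soon as the index is at least $4$.
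\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Wahl singularity $\frac1{n^2}(1,na-1)$ on a stable surface without local-to-global obstructions gives a divisor $\DD\binom na$ in the Koll\'ar--Shepherd-Barron--Alexeev (KSBA) moduli space. In \cite{U}, Urz\'ua used flips to find the minimal model of the general surface in the divisors through several known degenerations with $p_g=0$. At the Lee--Park surface with $K^2=1$ \cite{LP} he found Dolgachev surfaces of type $2,3$ along $\DD\binom21$, and rational surfaces along $\DD\binom41$, $\DD\binom51$ and $\DD\binom52$. That procedure starts from a given degeneration, so it does not say which divisors exist elsewhere. Our purpose is to find all the pairs $(n,a)$, and the corresponding minimal models, for the whole moduli space with $K^2=1$.

A \emph{Godeaux surface} is a minimal surface of general type with $p_g=0$ and $K^2=1$. A \emph{stable limit} is the central fiber of a KSBA family over a disc $\D$ whose other fibers are canonical models of Godeaux surfaces. We write $(n,a)$ for the Wahl singularity above, normalized by $a\le n/2$. Let $\LL$ be the following set of $44$ pairs.
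\[
\begin{array}{c|l}
a & n\\ \hline
1 & 2,\ 3,\ 4,\ 5,\ 6,\ 7\\
2 & 5,\ 7,\ 9,\ 11\\
3 & 7,\ 8,\ 10,\ 11,\ 13\\
4 & 9,\ 11,\ 13,\ 15,\ 17,\ 19\\
5 & 11,\ 12,\ 13,\ 14,\ 16,\ 17,\ 18,\ 19,\ 21,\ 24\\
7 & 16,\ 17,\ 18,\ 19,\ 23,\ 24,\ 25,\ 26,\ 31\\
8 & 19,\ 21,\ 27,\ 29
\end{array}
\]

\begin{theorem}\label{main}\leavevmode
\begin{enumerate}
\item Let $W$ be a stable limit of Godeaux surfaces, not necessarily normal, with a T-singularity $\frac1{kn^2}(1,kna-1)$, where $n\ge2$. Then $(n,a)\in\LL$ or $(n,a)=(30,7)$. If the Godeaux surfaces are simply connected, then $(n,a)\in\LL$.
\item For every $(n,a)\in\LL$, the closure of the moduli space of simply connected Godeaux surfaces contains a divisor whose general point is a normal surface with only one singularity, of type $(n,a)$. The same holds for $(30,7)$ if simple connectedness is dropped.
\item Let $W$ be a stable limit of simply connected Godeaux surfaces with one Wahl singularity $(n,a)$, and otherwise at most du Val singularities. If $n\ge4$, then $W$ is rational. If $n=3$, then $W$ is rational or birational to a Dolgachev surface of type $2,3$. If $n=2$, then the latter holds.
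\end{enumerate}
\end{theorem}

Stern and Urz\'ua \cite[\S5]{SU} tabulated the examples known to them, together with their minimal models. Their table contains entries of $\LL$, and it shows that both possibilities for $n=3$ occur. Our constructions do not use it. Some of the rational divisors were described through plane curves in \cite{U2}. In the other direction, Rana and Urz\'ua \cite{RU} bounded T-singularities on non-rational surfaces, and Evans and Smith \cite{ES} obtained similar bounds by symplectic methods when $p_g>0$. The rational case is stated as open in \cite{FRU}, and by (3) it is the case that matters here. Non-rational degenerations of Godeaux surfaces are studied in \cite{Ka,DRU}. Part (3) is the easy part of the theorem and is close to those works; its case $n=2$ is \cite[Remark 5.3]{U}. The main point is that (1) and (2) match. We do not count the irreducible divisors with a given $(n,a)$, and we do not obtain the analogous lists for $K^2=2,3$.

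After the preliminaries in \S\ref{prelim}, we attach in \S\ref{method} a nef class to any Wahl singularity on a stable limit. The $(-1)$-curve which appears there is the one in the ``long diagrams'' of \cite{RU}, and the idea of removing the other singularities symplectically comes from \cite{ES}. In \S\ref{nodal} we reverse the process, and build surfaces to which the smoothing method of \cite{LP} applies. Theorem \ref{main} is proved in \S\ref{godeaux}.

We work over $\C$. Strict transforms keep the name of the original curve, and $2^s$ inside a continued fraction stands for $s$ entries equal to $2$.

\section{Preliminaries}\label{prelim}

\subsection{Wahl chains}\label{chains}

The minimal resolution of a Wahl singularity has as exceptional divisor a chain of smooth rational curves. These chains are obtained from $[4]$ by reversals and by the operation $[c_1,\dots,c_\ell]\mapsto[2,c_1,\dots,c_\ell+1]$ \cite[Prop.~3.11]{KSB}. The log discrepancy of a curve in the chain is $\lambda=t/n$, where the integers $t$ are computed as follows. The initial curve, called the \emph{center}, has $t=1$. The operation does not change the old values, and the new curve receives the old index. The index is always the sum of the values at the two ends. See \cite[Prop.~2.1]{FRU}.

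Thus every Wahl chain can be written as
\[
[2^s,b_1,\dots,b_m],\qquad b_1\ge3,\qquad \ell=s+m .
\]
We name its curves $A_s,\dots,A_1,C_1,\dots,C_m$, in this order. The $A_i$ form the \emph{tail}, and $D=C_1+\dots+C_m$ is the \emph{body}. If $m=1$, then $b_1=s+4$ and $(n,a)=(s+2,1)$. If $m\ge2$, then $s\ge1$, $b_m=s+2$, and $[b_1,\dots,b_{m-1},2]$ is a Wahl chain. The recursion gives $\ell\le n-1$ and
\begin{equation}\label{discr}
\lambda(C_i)\le\lambda(C_m)=\frac an\le\frac12,\qquad \lambda(A_s)=1-\frac an,\qquad \frac an\ge\frac1{s+2}.
\end{equation}
It also gives $K\cdot D=\ell+1$, and so $D^2=-\ell-3$. Contracting the chain raises $K^2$ by $\ell$.

We define $d_i=d(C_i)=(2K+D)\cdot C_i$. For $m=1$ we have $d_1=s$. For $m\ge2$,
\[
d_1=b_1-3,\qquad d_i=b_i-2\quad(1<i<m),\qquad d_m=s-1 .
\]
These numbers are nonnegative and add up to $\ell-1$. Table \ref{bodies} lists all the bodies with $2\le m\le5$. Together with $[2^s,s+4]$ for $0\le s\le5$, its last column describes $\LL$.

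\begin{table}[htbp]
\[
\begin{array}{l|l|l|c}
b_1,\dots,b_{m-1} & d_1,\dots,d_{m-1} & (n,a) & \text{in $\LL$ for}\\ \hline
\underline5 & 2 & (3+2s,2) & s\le4\\ \hline
\underline6,2 & 3,0 & (4+3s,3) & s\le3\\
3,\underline5 & 0,3 & (5+3s,3) & s\le2\\ \hline
\underline7,2,2 & 4,0,0 & (5+4s,4) & s\le3\\
3,2,\underline6 & 0,0,4 & (7+4s,4) & s\le3\\
4,\underline5,2 & 1,3,0 & (7+5s,5) & s\le2\\
3,\underline5,3 & 0,3,1 & (8+5s,5) & s\le2\\ \hline
\underline8,2,2,2 & 5,0,0,0 & (6+5s,5) & s\le3\\
3,2,2,\underline7 & 0,0,0,5 & (9+5s,5) & s\le3\\
4,2,\underline6,2 & 1,0,4,0 & (10+7s,7) & s\le3\\
3,\underline6,2,3 & 0,4,0,1 & (11+7s,7) & s\le2\\
5,\underline5,2,2 & 2,3,0,0 & (9+7s,7) & s\le2\\
3,2,\underline5,4 & 0,0,3,2 & (12+7s,7) & s\le2\\
4,\underline5,3,2 & 1,3,1,0 & (11+8s,8) & s\le2\\
3,3,\underline5,3 & 0,1,3,1 & (13+8s,8) & s\le2
\end{array}
\]
\caption{Bodies with $2\le m\le 5$. The center is underlined.}\label{bodies}
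\end{table}

\subsection{$\Q$-Gorenstein smoothings}\label{smoothings}

Let $W$ be a rational projective surface with only Wahl singularities, with $K_W$ nef and $K_W^2=1$. Let $X$ be its minimal resolution, and let $C$ be the reduced exceptional divisor. If $H^2(T_X(-\log C))=0$, then $W$ has no local-to-global obstructions \cite[Thm.~2]{LP}. Its $\Q$-Gorenstein smoothings are then Godeaux surfaces. Moreover, each singularity of $W$ defines a divisor through the stable model of $W$, whose general point has only that singularity \cite[\S\S3.1--3.2]{U}.

Topologically, smoothing $(n,a)$ replaces a neighborhood of the chain by a rational homology ball. The map from the fundamental group of the link to that of the ball is a surjection $\Z/n^2\to\Z/n$. The group $\Z/n^2$ is generated by a meridian of either end of the chain. It is also generated by a meridian of the center, because modulo $n$ the meridians satisfy the same linear recursion as the numbers $t$.

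We will use this as in \cite{LP}. Suppose that a smooth rational curve meets $C$ transversally at exactly two points. Then the two meridians are conjugate up to inversion in $\pi_1(X\setminus C)$, so they are both trivial if they belong to chains of coprime indices. If every chain has an end or a center with trivial meridian, then $X\setminus C$ and the smoothings of $W$ are simply connected.

\subsection{Nodal curves}\label{log}

Let $D$ be a reduced nodal curve on a smooth rational projective surface $Y$. We call $(Y,D)$ \emph{unobstructed} if $H^2(T_Y(-\log D))=0$, that is, if $\Omega^1_Y(\log D)(K_Y)$ has no nonzero sections. The following rules are standard; compare \cite[\S4]{PSU}.

\begin{enumerate}
\item[(a)] An unobstructed pair remains so after removing components of $D$.
\item[(b)] Let $\pi$ be the blow-up of a node, and take the reduced total transform of $D$. The new pair is unobstructed if and only if the old one is, since its sheaf is $\pi^*T_Y(-\log D)$.
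\item[(c)] Let $B$ be a smooth component of $D$ such that $(Y,D-B)$ is unobstructed. The sequence
\[
0\to T_Y(-\log D)\to T_Y(-\log(D-B))\to\O_B(B)\to0
\]
shows that $(Y,D)$ is unobstructed if $H^1(T_Y(-\log(D-B)))\to H^1(\O_B(B))$ is onto. This map is the obstruction to lifting $B$ to a first order deformation. The condition is automatic if $B$ is rational and $B^2\ge-1$.
\item[(d)] An unobstructed pair has a deformation which smooths any chosen set of nodes and keeps the others, because the local-to-global obstructions lie in $H^2(T_Y(-\log D))$. The general deformed pair is unobstructed, since a twisted logarithmic form on it would specialize to one on $(Y,D)$.
\end{enumerate}

\section{Method of identification}\label{method}

\subsection{Isolating one singularity}

Let $W$ be as in Theorem \ref{main}(1), and let $S$ be the Godeaux surface which resolves a nearby fiber $W_t$. It may be impossible to smooth the other singularities of $W$ algebraically while keeping a Wahl point. We therefore allow almost complex surfaces. A \emph{curve} is then an irreducible pseudoholomorphic curve, and the words effective and nef refer to these curves.

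\begin{lemma}\label{isolate}
There is a closed almost complex $4$-manifold $X$, with canonical class $K$, containing the Wahl chain $C$ of $(n,a)$, such that $S$ is obtained by replacing a neighborhood of $C$ by the rational homology ball. In particular $b_1(X)=0$, $b^+(X)=1$ and $K^2=1-\ell$. Moreover, with
\[
H=K+\sum_{G\subset C}(1-\lambda(G))\,G,
\]
the following hold.
\begin{enumerate}
\item[(P1)] Distinct curves intersect nonnegatively, and $G^2+K\cdot G\ge-2$ for every curve $G$.
\item[(P2)] The class $H$ is nef, and $H\cdot G>0$ for every curve with $K\cdot G<0$.
\item[(P3)] If an integral class $E$ satisfies $E\cdot(K+E)\ge0$ and $H\cdot E>0$, then $K+E$ is effective.
\end{enumerate}
If $W$ has one Wahl singularity and otherwise only du Val singularities, then we can take $X$ to be its minimal resolution.
\end{lemma}

\begin{proof}
In the last situation $H$ is the pull-back of $K_W$, and (P3) is Riemann--Roch.

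In general, we embed the family in projective space by a multiple $\nu K$. Let $\omega$ be $1/\nu$ times the Fubini--Study form, and let $\B$ be a Milnor ball around the given point. The germ $W\cap\B$ has a $\Q$-Gorenstein deformation inside $\B$ whose general fiber $U$ has one singularity, of type $(n,a)$; see \cite[\S3.2]{U}. For $k=1$ this is the trivial deformation.

For small values of the parameters, $U$ and $W_t$ are $C^\infty$-close on a collar of $\partial\B$. We glue $U$ to $W_t\setminus\B$ along this collar. As the link is a lens space, the two restrictions of $\omega$ differ by the differential of a small $1$-form. By cutting off this $1$-form we get a closed $2$-form $\omega_0$ on the glued space, nondegenerate away from the singular points. We choose a compatible almost complex structure $J$ which is the given complex structure away from the collar.

Let $X$ be the minimal resolution of the Wahl point and of the du Val points of $W_t$. The $\Q$-Gorenstein deformation space of a T-singularity is smooth, so smoothing $U$ gives the same Milnor fiber as the original family. This proves the topological assertion. The classes $[\omega_0]$ and $H$ vanish on the exceptional curves, and they agree on each of the two glued pieces away from those curves. All the links are rational homology spheres, so $[\omega_0]=H$. This gives (P2), because the only curves of zero area are the exceptional ones. For (P1) see \cite[\S2.6]{MS}.

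Adding to $\omega_0$ a small closed $(1,1)$-form supported near the exceptional curves gives a symplectic form compatible with $J$. We now use the following consequence of the wall crossing formula \cite{KM,LL} and of Taubes' theorem \cite[Thm.~1.3]{T}. On a closed symplectic $4$-manifold with $b_1=0$, $b^+=1$ and a compatible $J$, if $L^2-K\cdot L\ge0$, then one of $L$ and $K-L$ is effective (possibly zero). We take $L=K+E$. The class $K-L=-E$ is not effective by (P2), and (P3) follows.
\end{proof}

The class $H$ is orthogonal to $C$, and $H^2=H\cdot K=1$. By (P2), a curve $G$ with $K\cdot G<0$ satisfies $G\cdot C\ge2$. Since $b^+=1$, the Hodge index theorem holds in $H^2(X,\Q)$.

\subsection{A nef adjoint class}

Let $M=2K+D$, where $D$ is the body of $C$. Then
\[
M^2=5-\ell,\qquad M\cdot K=3-\ell,\qquad M\cdot(K+D)=2 .
\]
Hence $M$ is effective, by (P3) applied to $E=K+D$.

\begin{lemma}\label{gamma}
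If $M$ is not nef, then there is a curve $\Gamma$ with $\Gamma^2=K\cdot\Gamma=-1$ and $\Gamma\cdot C=2$ which meets one curve $C_j$ of the body, and one of $A_1$, $A_s$. If it meets $A_s$, then $j<m$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be a curve with $M\cdot\Gamma<0$. Then $\Gamma^2<0$ and $M-\Gamma$ is effective. Since $M$ is nonnegative on the components of $C$, the curve $\Gamma$ is not one of them. So $K\cdot\Gamma<0$. It follows that $\Gamma^2=K\cdot\Gamma=-1$ and $\Gamma\cdot D\le1$.

Suppose that $\Gamma$ meets the tail at least twice. Let $A_i$ and $A_{i'}$, with $i\le i'$, be the first and the last curves of the tail that it meets. Then $F=\Gamma+A_i+\dots+A_{i'}$ is nef, $M\cdot F\le0$ and $\Gamma\cdot F\ge1$. This contradicts the effectiveness of $M-\Gamma$. As $\Gamma\cdot C\ge2$, we conclude that $\Gamma$ meets the body once and the tail once, say at $A_i$.

If $1<i<s$, then $2\Gamma+2A_i+A_{i-1}+A_{i+1}$ is nef and has negative intersection with $M$, which is impossible. Finally, if $\Gamma$ met $A_s$ and $C_m$, then $H\cdot\Gamma=0$ by \eqref{discr}.
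\end{proof}

If $M$ is nef, we put $N=M$ and $\delta=0$. Otherwise, let $G_0=\Gamma$, and let $G_1,\dots,G_s$ be the curves of the tail, starting with the one that meets $\Gamma$. We define $\delta\in\{1,s\}$ by $G_\delta=A_1$. The classes
\[
e_h=G_0+\dots+G_h\qquad(0\le h\le s)
\]
are pairwise orthogonal, and $e_h^2=K\cdot e_h=-1$. We have $D\cdot e_h=1$ for $h<\delta$, and $D\cdot e_h=2$ for $h\ge\delta$. We write $\overline G=G+\sum_h(G\cdot e_h)e_h$ for the projection of a class $G$ to their orthogonal complement, and we put
\[
N=\overline M=M-e_0-\dots-e_{\delta-1}.
\]
In both cases
\begin{equation}\label{numbers}
N^2=5-\ell+\delta,\qquad N\cdot K=N^2-2,\qquad N\cdot(K+D)=2 .
\end{equation}
When $\delta>0$, we have $N\cdot C_j=d_j-\delta$, and $N\cdot C_i=d_i$ for $i\ne j$.

\begin{proposition}\label{nef}
The class $N$ is effective and nef. In particular $\ell\le5+\delta$. If $\delta>0$, then
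\[
d_j\ge\delta\qquad\text{and}\qquad d_{j+1}+\dots+d_m\le2 .
\]
\end{proposition}

\begin{proof}
We may assume $\delta>0$. The projection of a curve is effective or zero, so $N$ is effective. Let $G$ be a curve with $N\cdot G=M\cdot\overline G<0$. It is not one of the $G_h$. If $\overline G^2\ge0$, then $\overline G$ would be nef. Hence
\begin{equation}\label{neg}
G^2+\sum_h\mu_h^2<0,\qquad\text{where }\mu_h=G\cdot e_h,\quad 0\le\mu_0\le\dots\le\mu_s .
\end{equation}

Suppose that $G$ is in the body. Then $G=C_j$ and $d_j<\delta\le s$. If $m=1$, this contradicts $d_1=s$. If $j=m>1$, then $\Gamma$ does not meet $A_s$, so $s\ge2$, $\delta=1$ and $d_m\ge1$, again a contradiction. If $j<m$, then all $\mu_h\ge1$, and $\mu_s=2$ when $j=1$. So \eqref{neg} gives $b_j\ge s+2$, and $b_j\ge s+5$ when $j=1$. In both cases $d_j\ge s$.

Thus $G$ is not in $C$. By (P1) and \eqref{neg} we have $K\cdot G\ge-1+\sum\mu_h^2$. Since $\delta\le s$,
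\[
0>N\cdot G=2K\cdot G+D\cdot G-\sum_{h<\delta}\mu_h\ge-2+2\mu_s^2+D\cdot G .
\]
Therefore all $\mu_h$ vanish, $K\cdot G<0$ and $G\cdot C\le1$. This contradicts (P2), so $N$ is nef.

The divisor $Z=e_s+C_1+\dots+C_j$ has $Z\cdot(K+Z)=0$ and $H\cdot Z=H\cdot\Gamma>0$. By (P3), the class $K+Z$ is effective. Hence $0\le N\cdot(K+Z)=2-\sum_{i>j}d_i$.
\end{proof}

\section{Wahl chains via nodal curves}\label{nodal}

\subsection{Weighted graphs}

We now undo the contraction of $\Gamma$ and the tail, for several chains at once.

\begin{definition}
A \emph{plan} is a finite collection of Wahl chains, together with a \emph{target} $\tau(Q)$ for each chain $Q$ with nonempty tail. The target is a curve in the body of one of the chains, possibly $Q$ itself. We require that
\[
w(B):=d(B)-\sum_{\tau(Q)=B}s_Q\ge0\qquad\text{and}\qquad\lambda(\tau(Q))\le\frac{a_Q}{n_Q}
\]
for all curves $B$ in the bodies and all $Q$ with a target. The \emph{graph} of the plan has the curves $B$ as vertices, with weights $w(B)$. It has an edge between consecutive curves of each body, and an edge from the first curve of the body of $Q$ to $\tau(Q)$.
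\end{definition}

The total weight is $\sum(m_Q-1)$. When $\tau(Q)$ is the center of a chain $P$, the second inequality follows from the first and \eqref{discr}, because then $s_Q\le\ell_P-1\le n_P-2$.

\begin{definition}
A \emph{realization} of a plan is an unobstructed pair $(Y,D)$ whose components are rational and are indexed by the vertices, together with a node for each edge. Different edges have different nodes, and the two branches at a node belong to the ends of its edge. We require $N=2K_Y+D$ to be nef, with $N\cdot B=w(B)$ for every $B$, and $N^2+N\cdot D=4$.
\end{definition}

\begin{proposition}\label{build}
If a plan has a realization, then there is a rational surface $W$ whose singularities are the Wahl singularities of the plan, such that $K_W$ is nef, $K_W^2=1$, and $H^2(T_X(-\log C))=0$ in the notation of \S\ref{smoothings}. For each $Q$ with a target, there is a $(-1)$-curve $\Gamma_Q$ on $X$ with $\Gamma_Q\cdot C=2$ which joins $\tau(Q)$ to the end $A_s$ of $Q$.
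\end{proposition}

\begin{proof}
We blow up once every node which does not correspond to an edge. At the node of the edge from $Q$ to $\tau(Q)$ we blow up $s+1$ times, where $s=s_Q$, always on the branch of $\tau(Q)$. This produces a tail $A_1,\dots,A_s$ followed by $\Gamma_Q$. Let $X$ be the resulting surface. Then
\[
M:=2K_X+D=N+\sum_Q\big(A_2+2A_3+\dots+(s-1)A_s+s\Gamma_Q\big).
\]
So $M\cdot B=d(B)$ for every component $B$ of $D$. By adjunction, $B$ has the required self-intersection. We contract the chains to obtain $W$.

The displayed formula gives $M^2=N^2-\sum s_Q$, while \S\ref{chains} gives $M^2=4K_W^2-\sum(\ell_Q-1)$. Hence $4K_W^2=N^2+N\cdot D=4$.

Let $H$ be the pull-back of $K_W$. Since $\lambda\le\frac12$ on the bodies, $2H-N$ is effective and supported on the chains and the $\Gamma_Q$. As $H\cdot\Gamma_Q=a_Q/n_Q-\lambda(\tau(Q))\ge0$, the class $H$ is nef. The vanishing follows from (a) and (b) in \S\ref{log}.
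\end{proof}

\subsection{Four sections of a ruling}

Consider a plan of total weight $4$. We look for a realization in which $N$ is the fiber $f$ of a ruling.

We split each vertex of weight $w>0$ into a tree with $w$ vertices, and distribute its edges among them. The four resulting vertices are labelled $1,2,3,4$, and the edges between them are called \emph{short}. We assume that there are no loops. We also assume that the vertices of weight zero span $v\le 4$ disjoint paths, called \emph{strings}, and that no two edges leaving the same string end at the same labelled vertex.

There are three \emph{pairings} $ij|kl$ of the labels. An edge \emph{belongs} to $ij|kl$ if it joins $i$ to $j$, or $k$ to $l$. A string \emph{fits} $ij|kl$ if every edge leaving it joins its first vertex to $i$ or $j$, or its last vertex to $k$ or $l$. A string may be read in either direction.

\begin{lemma}\label{load}
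Assign to each string a pairing which it fits, using at most two pairings in all. Define the load of a pairing as the number of short edges which belong to it, plus $r-1$ for each string with $r$ vertices assigned to it. If all three loads are at most $5-v$, then the plan has a realization.
\end{lemma}

\begin{proof}
Let $\mu=5-v$. In $\P^1_x\times\P^1_z$, ruled by $x$, we take the sections $z=0$, $z=\infty$, $z=1$, and the graph $\sigma_4$ of a rational function $\varphi$ of degree $\mu$. We name the first three $\sigma_1,\sigma_2,\sigma_3$, in an order such that the pairings assigned to strings pair $\sigma_4$ with $z=0$ or with $z=\infty$.

For each string with $r\ge2$ vertices we give $\varphi$ a marked zero or pole of order $r-1$, according to its pairing. All other zeros and poles are taken simple. After multiplying $\varphi$ by a general constant, the roots of $\varphi=1$ are simple too. Let $D$ be the union of the four sections, the fibers over the marked points, and one general fiber for each string with one vertex. Then $2K+D\sim f$.

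Over each marked point we blow up $r-1$ times to separate the two sections, and we add the exceptional curves to $D$. Each center is a triple point of $D$, so $2K+D\sim f$ still holds. The fiber becomes a chain of $r$ curves, with two sections meeting each end as the pairing prescribes. Now $D$ is nodal.

On a general fiber, $\Omega^1(\log(D-\sigma_4))(K)$ is an extension of $\O(-1)$ by $\O(-2)$. So this sheaf has no nonzero sections. We have blown up at most $2\mu$ points on $\sigma_4$, hence $\sigma_4^2\ge0$, and the pair is unobstructed by (c).

By the bound on the loads, each pairing $ij|k4$ has at least as many nodes in $\sigma_k\cap\sigma_4$ as it has short edges. An elementary transformation at such a node replaces it by a node in $\sigma_i\cap\sigma_j$. It preserves $2K+D\sim f$, and by (a), (b), (c) the pair remains unobstructed. In this way we obtain a node for every short edge.

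Finally, we use (d) to smooth the nodes which correspond to the edges of the splitting trees. Each tree of $w$ sections becomes an irreducible rational curve of degree $w$ over the base. A general fiber deforms with the surface, so $f$ remains nef.
\end{proof}

\begin{lemma}\label{six}
Suppose that the graph of a plan of total weight $4$ is connected, with six vertices and six edges. Suppose that its cycle has weight at least $2$, that every vertex of weight zero has valence at most $2$, and that at most one vertex of weight zero has valence $1$. Then the plan has a realization.
\end{lemma}

\begin{proof}
We split each vertex of positive weight on the cycle into a path running along the cycle, and the other vertices arbitrarily. We regard each string with two outgoing edges as a \emph{long edge}. There is at most one other string. The short and long edges form a connected graph on $1,2,3,4$ with four edges. It has no loops, because the cycle has weight at least $2$. At least $v-1$ of its edges are long, so at most $5-v$ are short. Hence a pairing which receives no strings has load at most $5-v$.

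Let $u\le5$ be the number of vertices of weight zero. The strings contribute $u-v$ to the loads in total. If $u=5$, then the four edges form a square with at most one long edge. In particular $v\le4$ in all cases.

If some pairing has no edge belonging to it, then all the strings fit it, and we assign them to it. Otherwise the four edges do not form a square, so $u\le4$, and two pairings $\Pi,\Pi'$ have exactly one edge each. If one of these two edges is short, we assign all the strings to its pairing, whose load is then $u-v+1$. If both are long, we assign the one belonging to $\Pi$ to $\Pi'$, and all the other strings to $\Pi$. In each case Lemma \ref{load} applies.
\end{proof}

\section{$K^2=1$}\label{godeaux}

\subsection{The singularities which cannot occur}

\begin{proof}[Proof of Theorem \ref{main}(1)]
We use the notation of \S\ref{method}. By Table \ref{bodies}, every chain with $\ell\le6$ is in $\LL$, except for $(14,3)$.

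Let $\ell\ge7$. By Proposition \ref{nef} we have $\delta\ge2$. So $\delta=s$, $j<m$, $m\le5$ and $s-1=d_m\le2$. Therefore $(m,s)$ is $(5,2)$, $(4,3)$ or $(5,3)$. All chains of the first kind are in $\LL$. If $s=3$, then $d_m=2$, so $d_j$ is the last nonzero number among $d_1,\dots,d_{m-1}$, and $d_j\ge3$. Table \ref{bodies} leaves
\[
(17,4),\ (19,4),\ (22,5),\ (21,5),\ (24,5),\ (31,7),\ (30,7).
\]
It remains to examine $(14,3)$, $(22,5)$ and $(30,7)$.

\medskip
\noindent\textbf{The chain $(14,3)=[2,2,2,3,5,5]$.} Here $(d_i)=(0,3,2)$, and $\delta>0$ since $\ell=6$.

If $\delta=3$, then $j=2$, and $\overline C_1^{\,2}=-2$, $\overline C_2^{\,2}=-1$, $\overline C_1\cdot\overline C_2=2$. So $\overline C_1+\overline C_2$ has square $1$ and is orthogonal to $N$. Since $N^2=2$, this contradicts the index theorem.

If $\delta=1$, then $j\in\{2,3\}$ and $N^2=N\cdot\overline C_1=\overline C_1^{\,2}=0$. Hence $\overline C_1$ and $N$ are proportional. But their intersections with $(C_2,C_3)$ are $(4,0)$ and $(2,2)$ if $j=2$, and they are $(1,3)$ and $(3,1)$ if $j=3$.

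\medskip
\noindent\textbf{The chain $(22,5)=[2,2,2,4,5,2,5]$.} Here $\delta=3$, $j=2$ and $N^2=1$. We have $\overline C_1^{\,2}=-3$, $\overline C_2^{\,2}=-1$ and $\overline C_1\cdot\overline C_2=2$. The class $\overline C_1+2\overline C_2+C_3$ has square $3$ and intersection $1$ with $N$. This also contradicts the index theorem.

\medskip
\noindent\textbf{The chain $(30,7)=[2,2,2,5,5,2,2,5]$.} Here $\Gamma$ meets $A_3$ and $C_2$, and $K^2=-7$. One computes that
\[
R=3K-15\Gamma-11A_3-7A_2-3A_1+C_1-C_2+C_4+2C_5
\]
is orthogonal to $K$, to $\Gamma$, and to every component of $C$. So $R^2=R\cdot H=0$, and $R$ is a torsion class.

Suppose that $S$ is simply connected. Then so is $X$, and $R=0$. The components of $C$ are therefore linearly dependent in $H^2(X,\Z/3)$. This gives a nonzero homomorphism $H_1(X\setminus C,\Z)\to\Z/3$. Its restriction to the group $\Z/900$ of the link factors through $\Z/30$. Hence it extends over the rational homology ball to $H_1(S,\Z)$, a contradiction.
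\end{proof}

\subsection{The boundary divisors}

\begin{proof}[Proof of Theorem \ref{main}(2)]
By Proposition \ref{build} and \S\ref{smoothings}, it is enough to place each pair in a plan with a realization, and then to check the fundamental group. Most of our plans have two chains $Q$ and $P$. We denote the curves of their bodies by $Q_i$ and $P_i$.

\medskip
\noindent\textbf{Bodies of length five.} Let $Q\in\LL$ have $m=5$, with $Q\ne(26,7)$. We take $P=[2^r,r+4]=(r+2,1)$, and we let each chain have the center of the other as its target. We choose $r=2$ if $n$ is odd and $s\le2$, $r=1$ if $Q=(16,7)$, and $r=3$ in the remaining cases. For $Q=(11,5)$ we also use $r=4$.

Let $Q_c$ be the center of $Q$. Table \ref{bodies} shows that in each case $s\le r<d_c$ and $\gcd(n,r+2)=1$. It also shows that the weight $d_1+\dots+d_c-s$ of the cycle is at least $2$. The only vertex of valence $3$ is $Q_c$, which has positive weight, and the only vertex of valence $1$ is $Q_5$. So Lemma \ref{six} applies. This realizes $18$ chains with $m=5$, together with $(3,1)$, $(4,1)$, $(5,1)$ and $(6,1)$.

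\medskip
\noindent\textbf{Shorter bodies.} We again take the center of the other chain as target for the six plans
\[
\begin{gathered}
\{(9,4),(7,2)\},\quad\{(11,4),(7,2)\},\quad\{(12,5),(7,2)\},\quad\{(13,5),(7,2)\},\\
\{(7,3),(10,3)\},\quad\{(8,3),(11,3)\}.
\end{gathered}
\]
Both centers have positive weight and lie on the cycle, and the last vertex of the second chain has weight $1$. So Lemma \ref{six} applies.

Next, let $Q$ be $(13,4)$ or $(17,5)$, and let $P=(5,2)$. We take as $\tau(Q)$ the center of $Q$, and $\tau(P)=Q_4$. The weights are $(2,0,0,0)$ or $(1,1,0,0)$ on $Q$, and $(2,0)$ on $P$. The cycle has weight $2$, and Lemma \ref{six} applies once more.

\medskip
\noindent\textbf{Plans with a trivalent vertex of weight zero.} For the plans in Table \ref{special} we apply Lemma \ref{load} directly. The inequalities on $\lambda$ are immediate from \S\ref{chains}. The last vertex of the displayed string is joined to $2$ and $3$. Its first vertex is joined to $1$ or to no labelled vertex. So the string fits $14|23$, and we assign it to this pairing.

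In the fourth row we add the chain $[4]=(2,1)$ as an isolated vertex. In the fifth row $Q_2$ is a second string. In these two rows $v=2$ and the loads are at most $2$. In the other rows $v=1$ and the loads are at most $4$.

\begin{table}[htbp]
\small
\[
\begin{array}{c|c|c|c|l|l|l}
Q&P&\tau(Q)&\tau(P)&\text{labels}&\text{string}&\text{short edges}\\ \hline
(26,7)&(3,1)&Q_4&Q_3&Q_3\colon1,2;\ Q_5\colon3;\ P_1\colon4&Q_2Q_1Q_4&12,\ 24\\
(15,4)&(7,2)&P_1&Q_3&Q_3\colon1,2;\ P_2\colon3;\ Q_4\colon4&Q_2Q_1P_1&12,\ 24\\
(19,4)&(11,2)&P_2&Q_3&P_1\colon1,2;\ Q_4\colon3,4&P_2Q_1Q_2Q_3&12,\ 34\\
(18,5)&(9,2)&P_2&Q_2&P_1\colon1,2;\ Q_3\colon3;\ Q_4\colon4&P_2Q_1Q_2&12,\ 34\\
(13,3)&(7,3)&P_1&Q_3&Q_1\colon1,2,4;\ Q_3\colon3&P_3P_2P_1&12,\ 24\\
(7,1)&(11,5)&P_1&Q_1&Q_1\colon1,2,3,4&P_5P_4P_3P_2P_1&12,\ 24,\ 34\\
(30,7)&-&Q_2&-&Q_1\colon2,3;\ Q_5\colon1,4&Q_4Q_3Q_2&14,\ 23
\end{array}
\]
\caption{The remaining plans of total weight $4$.}\label{special}
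\end{table}

\medskip
\noindent\textbf{The chain $(17,4)=[2,2,2,7,2,2,5]$.} This is the only pair left. We call it $Q$, take $P=(5,1)$, and put $\tau(Q)=P_1$ and $\tau(P)=Q_1$. The weights are $(1,0,0,2)$ on $Q$ and $0$ on $P$, so we need $N^2=1$.

For a general quadratic form $q(x,y)$, consider the del Pezzo surface of degree $1$
\[
w^2=z\big((z-y^2)^2+x^2y^2\big)+x^4q(x,y)\qquad\text{in }\P(1,1,2,3).
\]
By Bertini's theorem and a check along $x=0$, its only singularity is the node $(0:1:1:0)$. Let $Y_0$ be its minimal resolution, with exceptional curve $P_1$. The strict transform $Q_1$ of $\{x=0\}$ is a $(-1)$-curve meeting $P_1$ transversally at two points. The curve $Q_4=\{z=0\}$ is irreducible and rational, with a tacnode at $p=(0:1:0:0)$. At $p$ the functions $x,w$ are local coordinates, so $Q_1$ is transversal to both branches of $Q_4$. We have $P_1+Q_1+Q_4\sim-3K_{Y_0}$.

Let $Y\to Y_0$ be the two blow-ups which resolve the tacnode, with exceptional curves $Q_2$ and $Q_3$. Then $D=P_1+Q_1+\dots+Q_4$ is nodal and has a node for every edge. The class $N=2K_Y+D$ is the pull-back of $-K_{Y_0}$, so it is nef and has the required degrees. It remains to prove that $(Y,D)$ is unobstructed.

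On $Y$ the curve $Q_4\sim-2K_Y$ is smooth, and the double cover branched along it is a K3 surface. The preimage of $P_1+Q_2$ consists of four disjoint $(-2)$-curves. A section of $\Omega_Y^1(\log(P_1+Q_2+Q_4))(K_Y)$ pulls back to a $1$-form with logarithmic poles along these four curves only. Their classes are independent, so the form has no residues and is zero. Adding the $(-1)$-curve $Q_3$ by (c), we see that $(Y,D-Q_1)$ is unobstructed.

Since $Q_1^2=-2$ on $Y$, the space $H^1(\O_{Q_1}(Q_1))$ has dimension $1$. By (c), it suffices to find a first order deformation of $(Y,D-Q_1)$ to which $Q_1$ does not lift. Replace $x^2y^2$ by $(x-\varepsilon y)^2y^2$ in the equation, where $\varepsilon^2=0$. The curve $Q_4$ is unchanged and the node of the surface moves to $x=\varepsilon y$, so $(Y,D-Q_1)$ deforms. The unique lift of the $(-1)$-curve $Q_1\subset Y_0$ lies in $x=\varepsilon y$, and this does not contain the constant section $p$. So $Q_1$ does not lift to the deformation of $Y$.

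\medskip
\noindent\textbf{The fundamental group.} Apart from the fourth and the last rows of Table \ref{special}, each plan has two chains of coprime indices, and $\tau(P)$ is the center or an end of $Q$. The curve $\Gamma_P$ then shows that the smoothings are simply connected, by \S\ref{smoothings}.

In the fourth row, the chain $[4]$ comes from a fiber, which meets $P_1$ at nodes that are blown up once. Since $\gcd(2,9)=1$, the meridians of $[4]$ and of the center $P_1$ are trivial. The curve $\Gamma_Q$ now shows that the meridian of an end of $Q$ is trivial as well. For the last row there is nothing to check.
\end{proof}

\subsection{The minimal models}

\begin{proof}[Proof of Theorem \ref{main}(3)]
Let $X$ be the minimal resolution of $W$. It is simply connected, with $p_g=0$. The case $n=2$ is \cite[Remark 5.3]{U}, so we assume $\ell\ge2$. Suppose that $X$ is not rational. Let $X_0$ be its minimal model, and let $K_0$ be the pull-back of $K_{X_0}$. Then $K-K_0$ is effective. The class $K_0$ is nef, and it is not numerically trivial, since an Enriques surface is not simply connected.

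As $N$ is nef, \eqref{numbers} gives $N^2\ge2$. The index theorem then gives
\[
1\le N\cdot K_0\le N\cdot K=3-\ell+\delta .
\]
We also have $\ell-\delta\ge2$, because $\delta=s>0$ implies $m\ge2$ by Lemma \ref{gamma}. Hence $\ell-\delta=2$, $N^2=3$ and $N\cdot K_0=1$. By the index theorem $K_0^2=0$. So $X_0$ is a Dolgachev surface, of some type $p,q$. Its canonical class is $pq-p-q$ times an integral class, and therefore $\{p,q\}=\{2,3\}$.

It remains to exclude $n\ge4$, that is, $\ell\ge3$. In this case $\delta>0$. Contracting $\Gamma$ and the tail gives a smooth surface with $K^2=2-m$, so $m\ge2$. Since $\ell-\delta=2$, it follows that $m=2$, $\delta=s$ and $j=1$, and that this surface is $X_0$.

The image of $C_1$ in $X_0$ has arithmetic genus $1$ and self-intersection $s-1$. As $K_{X_0}$ is nef, we get $s=1$, and $C_1$ is the support of a fiber. Its class is then $2K_{X_0}$, $3K_{X_0}$ or $6K_{X_0}$. This is impossible, because $C_1\cdot C_2=1$ on $X_0$.
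\end{proof}

\begin{thebibliography}{DRU}

\bibitem[DRU]{DRU} E. Dias, C. Rito, G. Urz\'ua, \emph{On degenerations of $\Z/2$-Godeaux surfaces}, arXiv:2002.08836.

\bibitem[ES]{ES} J. D. Evans, I. Smith, \emph{Bounds on Wahl singularities from symplectic topology}, Algebr. Geom. 7 (2020), 59--85.

\bibitem[FRU]{FRU} F. Figueroa, J. Rana, G. Urz\'ua, \emph{Optimal bounds for many T-singularities in stable surfaces}, arXiv:2308.05624.

\bibitem[Ka]{Ka} A. Kazanova, \emph{Degenerations of Godeaux surfaces and exceptional vector bundles}, arXiv:1402.0254.

\bibitem[KSB]{KSB} J. Koll\'ar, N. I. Shepherd-Barron, \emph{Threefolds and deformations of surface singularities}, Invent. Math. 91 (1988), 299--338.

\bibitem[KM]{KM} P. B. Kronheimer, T. S. Mrowka, \emph{The genus of embedded surfaces in the projective plane}, Math. Res. Lett. 1 (1994), 797--808.

\bibitem[LP]{LP} Y. Lee, J. Park, \emph{A simply connected surface of general type with $p_g=0$ and $K^2=2$}, Invent. Math. 170 (2007), 483--505.

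\bibitem[LL]{LL} T.-J. Li, A. Liu, \emph{General wall crossing formula}, Math. Res. Lett. 2 (1995), 797--810.

\bibitem[MS]{MS} D. McDuff, D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc. Colloq. Publ. 52, 2012.

\bibitem[PSU]{PSU} H. Park, D. Shin, G. Urz\'ua, \emph{A simply connected numerical Campedelli surface with an involution}, arXiv:1108.0797.

\bibitem[RU]{RU} J. Rana, G. Urz\'ua, \emph{Optimal bounds for T-singularities in stable surfaces}, arXiv:1708.02278.

\bibitem[SU]{SU} A. Stern, G. Urz\'ua, \emph{KSBA surfaces with elliptic quotient singularities, $\pi_1=1$, $p_g=0$, and $K^2=1,2$}, arXiv:1409.4985.

\bibitem[T]{T} C. H. Taubes, \emph{$\mathrm{SW}\Rightarrow\mathrm{Gr}$: from the Seiberg--Witten equations to pseudo-holomorphic curves}, J. Amer. Math. Soc. 9 (1996), 845--918.

\bibitem[U]{U} G. Urz\'ua, \emph{Identifying neighbors of stable surfaces}, arXiv:1310.4353.

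\bibitem[U2]{U2} G. Urz\'ua, \emph{$\Q$-Gorenstein smoothings of surfaces and degenerations of curves}, Rend. Semin. Mat. Univ. Padova 136 (2016), 111--136.

\end{thebibliography}

\end{document}
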